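# Groups of exponential growth do not embed quasi-isometrically in Hilbert space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cornulier, Tessera and Valette conjectured that a finitely generated group which embeds quasi-isometrically in Hilbert space is virtually abelian. We prove this for all groups of exponential growth. More generally, a bounded degree graph that embeds quasi-isometrically in a superreflexive Banach space has growth at most $\exp(Cr^\alpha)$ for some $\alpha<1$, and this is optimal. We also obtain sharp compression and distortion bounds for all groups of exponential growth, and show that each such group contains an undistorted tree of almost the same growth rate. Finally, we prove the conjecture for branch groups and for groups whose random walk entropy is at least $n^{1/2-o(1)}$.

## 1. Introduction

Hilbert space compression measures how close a group comes to embedding quasi-isometrically in Hilbert space. Dreesen [Dr] bounded the compression exponent of free products and HNN-extensions, and Hume [Hu] computed it for splittings over finite groups. Many groups have exponent $1$. The basic question is which of them actually embed.

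**Conjecture** (Cornulier–Tessera–Valette [CTV]). *A finitely generated group that embeds quasi-isometrically in Hilbert space is virtually abelian.*

### Previous results

The conjecture was known for the following groups.

* **Groups containing a quasi-isometrically embedded binary tree**, by Bourgain's theorem [Bo]. These include non-amenable groups (Benjamini–Schramm [BS]) and solvable or linear groups of exponential growth (Cornulier–Tessera [CT]). Tessera [Te] found the sharp restriction on compression functions for spaces containing such a tree.
* **Amenable groups with Shalom's property $H_{FD}$** [CTV], including groups of polynomial growth. For the latter, Ryoo [Ry] proved sharp distortion bounds, extending work of Lafforgue–Naor [LN].
* **Groups whose random walk is faster than diffusive** (Austin–Naor–Peres [ANP], Naor–Peres [NP]). By work of Erschler [Er], these include the first Grigorchuk group.

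To our knowledge, the case of exponential growth was open. The route through Bourgain's theorem meets an old obstacle: asking whether every such group contains even an injective Lipschitz image of the infinite binary tree is equivalent to Rosenblatt's problem on supramenable groups [KMR]. We avoid this obstacle by working with the entropy of a random geodesic.

### Notation

Logarithms and entropies are in base $2$. Throughout, $\Gamma$ is an infinite connected graph with degrees at most $\Delta$ and path metric $d$. For integers $r\ge0$ put
$$h(r)=\log\max_{x}|B(x,r)|.$$
The function $h$ is non-decreasing and subadditive, and $1\le h(1)\le\log(\Delta+1)$. Hence
$$\omega:=\lim_{r\to\infty}h(r)/r=\inf_{r\ge1}h(r)/r .$$
We say that $\Gamma$ has *exponential growth* if $\omega>0$. For Cayley graphs this is the usual notion.

For $p\ge2$ and $K\ge1$, a Banach space $X$ is *$(p,K)$-convex* if
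$$\|x\|^p+K^{-p}\|y\|^p\le\tfrac12\big(\|x+y\|^p+\|x-y\|^p\big)\qquad(x,y\in X).\tag{1}$$
Hilbert space is $(2,1)$-convex. The space $L^q$ is $(q,1)$-convex for $2\le q<\infty$ and $(2,(q-1)^{-1/2})$-convex for $1<q\le2$. Every superreflexive space has an equivalent norm that is $(p,K)$-convex for some $p$ and $K$ [Pi, BCL].

We write $c_X(B)$ for the infimal bi-Lipschitz distortion of a metric space $B$ in $X$. Balls carry the metric induced from $\Gamma$. The *compression function* of $f:\Gamma\to X$ is
$$\rho_f(t)=\inf\{\|f(x)-f(y)\|:d(x,y)\ge t\}.$$

### New results

**Theorem 1.** *If $\Gamma$ embeds quasi-isometrically in a superreflexive Banach space, then there is $\alpha<1$ such that*
$$|B(x,r)|\le(\Delta+1)^{4r^{\alpha}}\qquad\text{for all }x\in\Gamma,\ r\ge1 .$$
*For a bi-Lipschitz embedding of distortion $D$ in a $(p,K)$-convex space, one can take $\alpha=1-1/M$ with $M=\lceil(64KD)^p\rceil+6$.*

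*Conversely, for every $\alpha<1$ there is a tree of maximal degree $3$, with root $o$, that embeds bi-Lipschitzly in Hilbert space and satisfies $|B(o,r)|\ge\exp(r^\alpha)$ for large $r$.*

In particular, **no finitely generated group of exponential growth embeds quasi-isometrically in Hilbert space**, or in any superreflexive space. The same holds for compactly generated locally compact groups, since each is quasi-isometric to a bounded degree graph of equivalent growth [CH]. The class of targets cannot be enlarged, because the infinite binary tree embeds bi-Lipschitzly in every non-superreflexive space [Ba].

**Theorem 2.** *Suppose $\Gamma$ has exponential growth, and put $\theta=\omega/h(1)$. Let $X$ be $(p,K)$-convex.*

1. *Every ball $B$ of radius $n\ge1$ and of maximal cardinality satisfies*
$$c_X(B)\ge\frac{\theta}{64K}(\log n)^{1/p}.$$
2. *Every Lipschitz map $f:\Gamma\to X$ satisfies*
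$$\int_1^\infty\Big(\frac{\rho_f(t)}{t}\Big)^p\,\frac{dt}{t}<\infty .$$

For $X=L^p$ both statements are sharp, already for free groups [Bo, Te].

Ryoo [Ry] proved the bound $c_X(B(1,n))\ge c_GK^{-1}(\log n)^{1/p}$ for groups $G$ of polynomial growth that are not virtually abelian. Together with Theorem 2, this gives a dichotomy.

**Corollary 3.** *Let $G$ be a finitely generated group that is not of intermediate growth. Either $G$ is virtually abelian, or there is $c>0$ such that its ball of radius $n$ has Euclidean distortion at least $c\sqrt{\log n}$ for every $n\ge2$.*

By Chou's theorem [Ch], this covers all finitely generated elementary amenable groups.

The next result is an analogue of the Benjamini–Schramm theorem with non-amenability replaced by exponential growth.

**Theorem 4.** *Let $\Gamma$ be vertex-transitive and let $\varepsilon>0$. Then $\Gamma$ contains a rooted subtree $T$ with at least $2^{(\omega-\varepsilon)n}$ vertices at each depth $n$, such that $d\le d_T\le C(\Delta,\varepsilon)\,d$ on $T$.*

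The tree need not branch at bounded intervals, so this does not answer Rosenblatt's question.

Our last theorem goes beyond growth.

**Theorem 5.** *Let $G$ be an infinite finitely generated group that embeds quasi-isometrically in Hilbert space.*

1. *There is $\beta<1/2$ such that $H(\mu^{*n})=O(n^\beta)$ for every symmetric finitely supported probability measure $\mu$ on every subquotient of $G$.*
2. *If a finitely generated subgroup of $G$ acts transitively on an infinite set, then none of its elements acts as a non-trivial finitely supported permutation.*
3. *$G$ is not a branch group.*

**What remains open.** We do not prove the full conjecture. A counterexample must have intermediate growth and random walk entropy $O(n^\beta)$ with $\beta<1/2$. We know of no group with both properties.

**Sources of the methods.** Lemma 6 and part (b) of Proposition 8 are the Markov convexity inequality of Lee–Naor–Peres [LNP], proved as in Mendel–Naor [MN]. The new point is that volume growth alone, through entropy, forces random geodesics to diverge at many scales. Using geodesic spanning trees to exploit growth goes back to Lyons [Ly]. The last step in the proof of Theorem 5(3) was suggested by Green's work on transitive sets [Gr].

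## 2. The main estimate

**Lemma 6.** *Let $X$ be $(p,K)$-convex. Let $F:\mathbb Z\to X$ be $1$-Lipschitz, constant on $t\le0$, and constant on $t\ge n$. Then*
$$\sum_{k\ge0}\sum_{t\in\mathbb Z}2^{-kp}\,\|F(t+2^k)-2F(t)+F(t-2^k)\|^p\le(2K)^pn .$$

*Proof.* Put
$$\mathcal E_k=\sum_{t\in\mathbb Z}2^{-kp}\|F(t+2^k)-F(t)\|^p .$$
Each $\mathcal E_k$ is finite, and $\mathcal E_0\le n$. Apply (1) to
$$x=\frac{F(t+2^k)-F(t-2^k)}{2^{k+1}},\qquad y=\frac{F(t+2^k)-2F(t)+F(t-2^k)}{2^{k+1}},$$
and sum over $t$. This gives
$$\mathcal E_{k+1}+(2K)^{-p}\sum_t2^{-kp}\|F(t+2^k)-2F(t)+F(t-2^k)\|^p\le\mathcal E_k .$$
Now sum over $k$. ∎

The next lemma says that a random vertex of large entropy is, on average, far from every fixed vertex.

**Lemma 7.** *Let $Z$ be a finitely supported random vertex of $\Gamma$, let $z\in\Gamma$, and let $L\ge1$ be an integer. Then*
$$H(Z)\le h(L)\Big(3+\frac{2\,\mathbb E\,d(Z,z)}{L}\Big).$$

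*Proof.* Put $j(x)=\lceil d(x,z)/L\rceil$ and $w(x)=2^{-1-j(x)(h(L)+1)}$. At most $2^{h(jL)}\le2^{jh(L)}$ vertices satisfy $j(x)=j$. Hence
$$\sum_xw(x)\le\sum_{j\ge0}2^{-1-j}=1 .$$
Gibbs' inequality gives
$$H(Z)\le\mathbb E[-\log w(Z)]\le1+(h(L)+1)\Big(1+\frac{\mathbb E\,d(Z,z)}L\Big).$$
The claim follows because $h(L)\ge1$. ∎

**Proposition 8.** *Let $L,n\ge1$ be integers and let $0<\theta\le1$. Suppose that*
$$\frac{h(n)}n\ge\theta\,\frac{h(L)}L.\tag{2}$$
*Let $B$ be a ball of radius $n$ with $|B|=2^{h(n)}$, and put $J=\{k\in\mathbb N:12L/\theta\le2^k\le n\}$. There are random pairs $(Z_k,Z_k')$ of vertices of $B$, for $k\in J$, with the following properties.*

*(a) We have $d(Z_k,Z_k')\le2^{k+1}$ and $\mathbb E\,d(Z_k,Z_k')\ge\theta2^k/8$.*

*(b) Every $1$-Lipschitz map $f$ from $B$ to a $(p,K)$-convex space satisfies*
$$\sum_{k\in J}2^{-kp}\,\mathbb E\|f(Z_k)-f(Z_k')\|^p\le(4K)^p .$$

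*Proof.* Write $B=B(o,n)$. Give each vertex of $B\setminus\{o\}$ a parent, chosen among its neighbours that are closer to $o$. This defines a spanning tree of $B$ rooted at $o$.

Let $Y$ be uniformly distributed in $B$. For $t\ge0$, let $\gamma_t$ be the ancestor of $Y$ at depth $\min(t,d(o,Y))$. For $t<0$, put $\gamma_t=o$. Then $t\mapsto\gamma_t$ is $1$-Lipschitz, and $\gamma_t=Y$ for $t\ge n$. Moreover,
$$\gamma_s\text{ is a function of }\gamma_t\text{ whenever }s\le t.\tag{3}$$

Fix $k\in J$ and put $\ell=2^k$. For each $t$, let $U_t=\gamma_{t+\ell}$, and let $U_t'$ be a conditionally independent copy of $U_t$ given $\gamma_t$. Independently, choose $\tau$ uniformly in $\{-n,\dots,n-1\}$. Set
$$(Z_k,Z_k')=(U_\tau,U_\tau').$$

*(a)* Both $U_t$ and $U_t'$ lie within distance $\ell$ of $\gamma_t$. This proves the upper bound.

For the lower bound, put $H_t=H(\gamma_t)$. Then $H_t=0$ for $t\le0$ and $H_t=h(n)$ for $t\ge n$. By (3),
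$$H(U_t\mid\gamma_t)=H_{t+\ell}-H_t .$$
Since $\ell\le n$, telescoping gives
$$\sum_{t=-n}^{n-1}H(U_t\mid\gamma_t)=\ell\,h(n).$$
Apply Lemma 7 to the conditional law of $U_t$ given $\gamma_t$, and average over $z=U_t'$ and over $\gamma_t$. We obtain
$$H(U_t\mid\gamma_t)\le h(L)\Big(3+\frac{2\,\mathbb E\,d(U_t,U_t')}L\Big).$$
Averaging over $t$ gives
$$\frac{\ell\,h(n)}{2n}\le h(L)\Big(3+\frac{2\,\mathbb E\,d(Z_k,Z_k')}L\Big).$$
By (2) and the inequality $L\le\theta\ell/12$,
$$\mathbb E\,d(Z_k,Z_k')\ge\frac{\theta\ell}4-\frac{3L}2\ge\frac{\theta\ell}8 .$$

*(b)* By (3), the vector $v_t=2f(\gamma_t)-f(\gamma_{t-\ell})$ is a function of $\gamma_t$. Therefore $f(U_t)-v_t$ and $f(U_t')-v_t$ have the same law. It follows that
$$\mathbb E\|f(U_t)-f(U_t')\|^p\le2^p\,\mathbb E\|f(\gamma_{t+\ell})-2f(\gamma_t)+f(\gamma_{t-\ell})\|^p .$$
Multiply by $2^{-kp}/(2n)$ and sum over $t$ and $k$. Lemma 6, applied to each realization of $F(t)=f(\gamma_t)$, bounds the result by $(4K)^p/2$. ∎

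**Corollary 9.** *Under the hypotheses of Proposition 8, suppose $B$ embeds with distortion $D$ in a $(p,K)$-convex space. Then*
$$\log\frac{\theta n}{24L}\le\Big(\frac{32KD}{\theta}\Big)^p.\tag{4}$$

*Proof.* Normalize the embedding so that $d(x,y)/D\le\|f(x)-f(y)\|\le d(x,y)$. By (a) and Jensen's inequality, each term in (b) is at least $(\theta/(8D))^p$. Thus $|J|\le(32KD/\theta)^p$. On the other hand, $|J|\ge\log(\theta n/(12L))-1$. ∎

## 3. Proofs of Theorems 1 and 2

### The growth bound

Renorm the target so that it is $(p,K)$-convex. If $f:\Gamma\to X$ is a quasi-isometric embedding, then $x\mapsto(f(x),\delta_x)$ is a bi-Lipschitz embedding in $X\oplus_p\ell^p(\Gamma)$, as in [Dr, Lemma 2.1]. That space is again $(p,K)$-convex. We may therefore assume that the embedding is bi-Lipschitz, with distortion $D$.

Let $M=\lceil(64KD)^p\rceil+6$. We claim that
$$h(2^ML)<2^{M-1}h(L)\qquad\text{for every }L\ge1 .$$
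Otherwise (2) holds with $n=2^ML$ and $\theta=1/2$. Then (4) gives $M-\log48\le(64KD)^p$, contrary to the choice of $M$.

By induction, $h(2^{Mj})\le2^{(M-1)j}h(1)$ for all $j\ge0$. If $2^{Mj}\le r<2^{M(j+1)}$, subadditivity gives
$$h(r)\le\lceil r2^{-Mj}\rceil\,h(2^{Mj})\le2r\,2^{-j}h(1)\le4h(1)\,r^{1-1/M}.$$
This is the first assertion of Theorem 1.

### Sharpness

Fix $m\ge2$ and put $b=2^m$. Let $A$ be the set of non-negative integers all of whose base-$b$ digits are less than $b/2$. Let $T$ be the rooted tree in which a vertex of depth $t$ has two children if $t\in A$, and one child otherwise. Related trees appear in [LNP].

There are $2^{|A\cap[0,r)|}$ vertices at depth $r$, and $|A\cap[0,b^j)|=(b/2)^j$. Hence $\log|B(o,r)|\ge c_m\,r^{1-1/m}$ for some $c_m>0$.

Partition the edges into *arms*, the maximal descending paths whose interior vertices have exactly one child. Let $f(x)\in\ell^2(\text{arms})$ record how many edges of each arm lie on the path from $o$ to $x$. Then $f$ is $1$-Lipschitz. Also, $\|f(x)-f(y)\|$ is at least the number of edges that the path $[x,y]$ has in any one arm.

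For $x\ne y$, the path $[x,y]$ contains a descending path with $\ell\ge d(x,y)/2$ edges. We show that at least $\ell/(4b)$ of these lie in a single arm.

This is trivial if $\ell<2b$. Otherwise choose $j\ge1$ with $2b^j\le\ell<2b^{j+1}$. The depths of the initial vertices of these edges form $\ell$ consecutive integers, so they include a block $[ab^j,(a+1)b^j)$. The second half of this block avoids $A$. It yields $b^j/2\ge\ell/(4b)$ edges in one arm.

Thus $f$ has distortion at most $8b$. Choosing $m$ with $1-1/m>\alpha$ completes the proof of Theorem 1. ∎

### Proof of Theorem 2

Condition (2) holds for every $n$, with $L=1$ and $\theta=\omega/h(1)$.

If $n\ge(24/\theta)^2$, the left side of (4) is at least $\frac12\log n$, and part 1 follows. For smaller $n$, the asserted lower bound is at most $1$.

For part 2, assume that $f$ is $1$-Lipschitz. Proposition 8(a) implies
$$\mathbb P\big(d(Z_k,Z_k')\ge\theta2^k/16\big)\ge\theta/32 .$$
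Insert this in Proposition 8(b) and let $n\to\infty$. We obtain
$$\sum_{k:\,2^k\ge12/\theta}\Big(\frac{\rho_f(\theta2^k/16)}{2^k}\Big)^p\le\frac{32\,(4K)^p}{\theta}.$$
Since $\rho_f$ is finite and non-decreasing, the integral converges. ∎

## 4. Undistorted trees: proof of Theorem 4

If $\varepsilon\ge\omega$, a geodesic ray suffices, so assume $\varepsilon<\omega$. Fix a vertex $o$, and let $S_n$ be the sphere of radius $n$ about $o$. By transitivity, $|S_{n+m}|\le|S_n||S_m|$. Spheres have the same exponential growth rate as balls, so $|S_n|\ge2^{\omega n}$ for all $n$.

**Step 1: finite trees.** Put $q=2^{-\varepsilon/4}$. Choose $A=A(\Delta,\varepsilon)$ so large that
$$\sum_{s\ge1}(\Delta q^A)^s\le1-q .$$
Take a spanning tree of $B(o,n)$ as in Proposition 8. For distinct vertices $u,w$ of equal depth, let $a(u,w)$ be their tree distance to their last common ancestor. Call $u$ and $w$ *rivals* if $a(u,w)>A\,d(u,w)$.

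Retain each edge of the tree independently with probability $q$. A vertex *survives* if its whole path from $o$ is retained. Let $u\in S_n$ have ancestral path $o=u_0,u_1,\dots,u_n=u$. Call $u$ *good* if it survives and no rival of any $u_j$ survives.

Condition on the survival of $u$. A rival $w$ of $u_j$ then survives with probability $q^{a(u_j,w)}\le q^{A\,d(u_j,w)}$. At most $\Delta^s$ vertices are at distance $s$ from $u_j$. So, with conditional probability at least $q$, no rival of $u_j$ survives.

For $j=1,\dots,n$, these are decreasing events in the remaining independent edge variables. Such events are positively correlated by Harris' inequality [Ha]. Therefore
$$\mathbb P(u\text{ is good})\ge q^n\cdot q^n=2^{-\varepsilon n/2}.$$
Fix an outcome with at least $2^{(\omega-\varepsilon/2)n}$ good vertices, and let $T_n$ be the union of their ancestral paths. No two vertices of $T_n$ are rivals.

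Let $x,y\in T_n$, with $y$ at least as deep as $x$. Let $y'$ be the ancestor of $y$ at the depth of $x$. Depth equals distance to $o$ in $\Gamma$, so $d_{T_n}(y,y')\le d(x,y)$, and hence $d(x,y')\le2d(x,y)$. Since $x$ and $y'$ are not rivals,
$$d_{T_n}(x,y)\le2A\,d(x,y')+d(x,y)\le(4A+1)\,d(x,y).\tag{5}$$

**Step 2: passing to a limit.** Put $\lambda=2^{\omega-\varepsilon}>1$ and fix $m\ge1$. We claim that, for large $n$, some vertex of $T_n$ has at least $\lambda^k$ descendants $k$ levels below it, for every $1\le k\le m$.

Suppose not. Then a vertex of depth $t$ has at most $\Delta^m\lambda^{n-t}$ descendants at depth $n$. This is clear when $n-t<m$. In general it follows by downward induction on $t$, using a level $k\le m$ at which the vertex has fewer than $\lambda^k$ descendants. At the root we obtain $2^{(\omega-\varepsilon/2)n}\le\Delta^m\lambda^n$, which fails for large $n$. This proves the claim.

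Move such a vertex to $o$ by an automorphism, and keep its descendants through $m$ levels. This gives a tree rooted at $o$ which satisfies (5) and has at least $\lambda^k$ vertices at each depth $k\le m$. Since $\Gamma$ is locally finite, a diagonal argument as $m\to\infty$ gives the required infinite tree. ∎

**Remark.** If $0<\varepsilon<\omega$, this tree does not embed bi-Lipschitzly in Hilbert space, by Theorem 1. By the main theorem of [LNP], any such tree contains complete binary trees of all finite depths with uniformly bounded distortion. Hence so does every group of exponential growth.

## 5. Beyond growth: proof of Theorem 5

Let $S$ be a finite symmetric generating set of $G$. As in Section 3, there is a bi-Lipschitz embedding $f$ of $G$ in Hilbert space. By Theorem 1, $G$ has subexponential growth, so it is amenable.

We use Gromov's averaging argument [CTV]. Averaging $x\mapsto\|f(xg)-f(x)\|^2$ with a right-invariant mean gives a conditionally negative definite function of $g$ that is comparable to $|g|^2$. Hence there are an orthogonal representation $\pi$ on a Hilbert space $\mathcal H$, a map $b:G\to\mathcal H$, and $c>0$ such that
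$$b(gh)=b(g)+\pi(g)b(h),\qquad\|b(g)\|\ge c|g|.\tag{6}$$

### Part 1: entropy

A symmetric finitely supported measure on a subquotient lifts to such a measure on a subgroup of $G$. Entropy does not increase under maps, so we may assume that $\mu$ is a measure on $G$. Let $W_n$ be the associated random walk.

We recall why $W_n$ is diffusive (compare [NP]). Put $v=\mathbb E\,b(W_1)$ and $P=\mathbb E\,\pi(W_1)$. The operator $P$ is a self-adjoint contraction, and $\mathbb E\,b(W_n)=\sum_{j<n}P^jv$. Use the identity $\pi(g)^{-1}b(g)=-b(g^{-1})$ and the fact that $W_n^{-1}$ has the same law as $W_n$. They give
$$\mathbb E\|b(W_{n+1})\|^2-\mathbb E\|b(W_n)\|^2=\mathbb E\|b(W_1)\|^2-2\Big\langle\sum_{j<n}P^jv,\,v\Big\rangle .$$
The inner product is non-negative, because $\sum_{j<n}x^j\ge0$ on $[-1,1]$. By (6), $\mathbb E|W_n|=O(\sqrt n)$.

Apply Lemma 7 with $z=1$ and $L=\lceil\sqrt n\,\rceil$, and then Theorem 1:
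$$H(W_n)=O\big(h(\lceil\sqrt n\,\rceil)\big)=O(n^{\alpha/2}).$$
Take $\beta=\alpha/2$. ∎

### Part 2: finitely supported permutations

We adapt the standard inverted orbit estimate for permutational wreath products.

Suppose that a finitely generated subquotient $\Lambda\le\operatorname{Sym}(\Omega)$ is transitive on an infinite set $\Omega$ and contains $a\ne1$ with finite support. Replacing $a$ by a power, we may assume that it has prime order. Then $\langle a\rangle$ acts freely on the support $F$ of $a$.

Let $\nu$ be uniform on $\langle a\rangle$, and let $\sigma$ be uniform on a finite symmetric generating set of $\Lambda$ containing $1$. The measure $\mu=\nu*\sigma*\nu$ is symmetric, and $\mu^{*n}$ is the law of
$$W=c_0s_1c_1\cdots s_nc_n,$$
where the $c_i\sim\nu$ and $s_i\sim\sigma$ are independent. Put $g_i=s_1\cdots s_i$ and $a_i=g_ic_ig_i^{-1}$. Then $W=a_0a_1\cdots a_ng_n$, and $a_i$ is supported in $g_iF$.

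Call an index $i$ *fresh* if $g_iF\not\subseteq\bigcup_{j<i}g_jF$. Condition on all the $s_i$, and on the $c_i$ at indices that are not fresh. Then $W$ determines the remaining $c_i$, by downward induction on $i$. Indeed, suppose that $a_0\cdots a_i$ is known and that $i$ is fresh. Choose $x\in g_iF$ outside the earlier sets $g_jF$. Then
$$(a_0\cdots a_i)^{-1}x=a_i^{-1}x,$$
and this point determines $c_i$ by freeness.

Thus $H(W)$ is at least the expected number of fresh indices. Fix $o\in F$ and let $O=\{g_0o,\dots,g_no\}$. There are at least $|O|/|F|$ fresh indices, so
$$H(W)\ge\mathbb E|O|/|F| .$$

Let $N$ be the number of pairs $(i,j)$ with $g_io=g_jo$. By Cauchy–Schwarz, $|O|\ge(n+1)^2/N$. The probability that $g_io=g_jo$ is the return probability to $o$ at time $|i-j|$ of the $\sigma$-walk on $\Omega$.

A symmetric irreducible chain on an infinite set, whose non-zero transition probabilities are bounded below, has return probabilities $O(k^{-1/2})$ at time $k$ [Wo, §14]. Hence $\mathbb EN=O(n^{3/2})$. Jensen's inequality gives $\mathbb E|O|\ge c'\sqrt n$ for some $c'>0$. This contradicts Part 1. ∎

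In particular, $G$ has no subquotient that is a permutational wreath product of a non-trivial group with a finitely generated group acting transitively on an infinite set.

### Part 3: branch groups

Suppose $G$ is a branch group. This means that $G$ acts faithfully and level-transitively on a locally finite rooted tree in which every vertex has at least two children, with the following property. Let $R_v$ be the subgroup of elements supported below the vertex $v$. Then, for each level, the direct product of the $R_v$ over that level has finite index in $G$.

The groups $R_v$ on one level are conjugate, so they are infinite. As direct factors of a finite index subgroup, they are finitely generated and undistorted in $G$.

They are also non-abelian: if $g\in R_v$ moves a vertex $w$, then $g$ commutes with no non-trivial element of $R_w$. The group $[R_v,R_v]$ contains the direct product of the groups $[R_w,R_w]$ over the descendants $w$ of $v$ on any level. It is therefore infinite.

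Fix a level with $N$ vertices, and denote its groups by $R_1,\dots,R_N$. We prove that
$$\sum_{s\in S}\|b(s)\|^2\ge\frac{c^2}4\sum_{i=1}^N\frac1i .\tag{7}$$
Since $N$ can be arbitrarily large, this is a contradiction.

**Step 1: splitting the cocycle.** This step is the usual argument for cocycles on products; compare Shalom [Sh].

Let $Q_i$ be the orthogonal projection onto the $R_i$-fixed vectors. By the spectral theorem, $Q_i$ is a strong limit of operators $\pi(\nu)$, where $\nu$ runs through the convolution powers of a lazy, symmetric, finitely supported generating measure on $R_i$. In particular, the $Q_i$ commute with one another, and $Q_j$ commutes with $\pi(R_i)$ for $j\ne i$. Put
$$P_i=(1-Q_i)\prod_{j\ne i}Q_j .$$
These projections are mutually orthogonal, and $\pi(G)$ permutes them by conjugation. For $j\ne i$, the group $R_j$ fixes the range of $P_i$ pointwise.

We claim that
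$$\|b(g)-P_ib(g)\|=o(|g|)\qquad\text{as }g\to\infty\text{ in }[R_i,R_i].\tag{8}$$
The map $Q_ib$ is a homomorphism on $R_i$, so it vanishes on $[R_i,R_i]$. It therefore suffices to show that $\|(1-Q_j)b(g)\|=o(|g|)$ on $R_i$, for each $j\ne i$.

For $g\in R_i$ and $h\in R_j$, the equality $b(gh)=b(hg)$ gives
$$(1-\pi(h))b(g)=(1-\pi(g))b(h).$$
Thus $(1-\pi(\nu))b$ is a bounded cocycle on $R_i$, for every finitely supported probability measure $\nu$ on $R_j$. Given $\eta>0$, choose $\nu$ so that this cocycle is within $\eta$ of the cocycle $(1-Q_j)b$ on a fixed finite symmetric generating set of $R_i$. Then
$$\|(1-Q_j)b(g)\|\le\eta\,|g|_{R_i}+C_\eta\qquad(g\in R_i).$$
Since $R_i$ is undistorted, (8) follows.

**Step 2: products of $m$ factors.** For $1\le m\le N$, define
$$\|\xi\|_{(m)}=\max_{|I|=m}\sum_{i\in I}\|P_i\xi\| .$$
This is a continuous $\pi(G)$-invariant seminorm. By (6), every $x\in G$ satisfies
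$$\|b(x)\|_{(m)}\le|x|\max_{s\in S}\|b(s)\|_{(m)}\le c^{-1}\|b(x)\|\max_{s\in S}\|b(s)\|_{(m)}.\tag{9}$$

Fix $t_i\in G$ with $t_iR_1t_i^{-1}=R_i$. Let $g\to\infty$ in $[R_1,R_1]$, and put
$$\ell=\|b(g)\|,\qquad g_i=t_igt_i^{-1},\qquad u_i=P_ib(g_i).$$
We have $\|b(g_i)\|=\ell+O(1)$, so (8) gives $\|u_i\|=\ell+o(\ell)$. For $x=g_1\cdots g_m$, the cocycle identity and (8) give
$$b(x)=u_1+\dots+u_m+o(\ell).$$
Hence $\|b(x)\|=\sqrt m\,\ell+o(\ell)$ and $\|b(x)\|_{(m)}=m\ell+o(\ell)$. Letting $\ell\to\infty$ in (9) yields
$$\max_{s\in S}\|b(s)\|_{(m)}\ge c\sqrt m\qquad(1\le m\le N).\tag{10}$$

**Step 3: combining all $m$.** Let $a_1\ge\dots\ge a_N$ be the numbers $\big(\sum_{s\in S}\|P_ib(s)\|^2\big)^{1/2}$ in non-increasing order. Put $w_i=\sqrt i-\sqrt{i-1}$. By (10),
$$a_1+\dots+a_m\ge c\,(w_1+\dots+w_m)\qquad(1\le m\le N).$$
The $w_i$ are positive and decreasing, so summation by parts gives $\sum a_iw_i\ge c\sum w_i^2$. By Cauchy–Schwarz and the bound $w_i\ge1/(2\sqrt i)$,
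$$\sum_{s\in S}\|b(s)\|^2\ge\sum_{i=1}^Na_i^2\ge c^2\sum_{i=1}^Nw_i^2\ge\frac{c^2}4\sum_{i=1}^N\frac1i .$$
This proves (7) and completes the proof of Theorem 5. ∎

## References

[ANP] T. Austin, A. Naor, Y. Peres, *The wreath product of $\mathbb Z$ with $\mathbb Z$ has Hilbert compression exponent $2/3$*, Proc. Amer. Math. Soc. 137 (2009).

[Ba] F. Baudier, *Metrical characterization of super-reflexivity and linear type of Banach spaces*, Arch. Math. 89 (2007).

[BCL] K. Ball, E. Carlen, E. Lieb, *Sharp uniform convexity and smoothness inequalities for trace norms*, Invent. Math. 115 (1994).

[Bo] J. Bourgain, *The metrical interpretation of superreflexivity in Banach spaces*, Israel J. Math. 56 (1986).

[BS] I. Benjamini, O. Schramm, *Every graph with a positive Cheeger constant contains a tree with a positive Cheeger constant*, Geom. Funct. Anal. 7 (1997).

[Ch] C. Chou, *Elementary amenable groups*, Illinois J. Math. 24 (1980).

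[CH] Y. Cornulier, P. de la Harpe, *Metric geometry of locally compact groups*, European Mathematical Society, 2016.

[CT] Y. de Cornulier, R. Tessera, *Quasi-isometrically embedded free sub-semigroups*, Geom. Topol. 12 (2008).

[CTV] Y. de Cornulier, R. Tessera, A. Valette, *Isometric group actions on Hilbert spaces: growth of cocycles*, Geom. Funct. Anal. 17 (2007).

[Dr] D. Dreesen, *Hilbert space compression for free products and HNN-extensions*, arXiv:1002.3879.

[Er] A. Erschler, *Critical constants for recurrence of random walks on $G$-spaces*, Ann. Inst. Fourier 55 (2005).

[Gr] B. Green, *On the width of transitive sets: bounds on matrix coefficients of finite groups*, Duke Math. J. 169 (2020).

[Ha] T. E. Harris, *A lower bound for the critical probability in a certain percolation process*, Proc. Cambridge Philos. Soc. 56 (1960).

[Hu] D. Hume, *Direct embeddings of relatively hyperbolic groups with optimal $\ell^p$ compression exponent*, arXiv:1111.6013.

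[KMR] J. Kellerhals, N. Monod, M. Rørdam, *Non-supramenable groups acting on locally compact spaces*, Doc. Math. 18 (2013).

[LN] V. Lafforgue, A. Naor, *Vertical versus horizontal Poincaré inequalities on the Heisenberg group*, Israel J. Math. 203 (2014).

[LNP] J. R. Lee, A. Naor, Y. Peres, *Trees and Markov convexity*, Geom. Funct. Anal. 18 (2009).

[Ly] R. Lyons, *Random walks and the growth of groups*, C. R. Acad. Sci. Paris 320 (1995).

[MN] M. Mendel, A. Naor, *Markov convexity and local rigidity of distorted metrics*, J. Eur. Math. Soc. 15 (2013).

[NP] A. Naor, Y. Peres, *Embeddings of discrete groups and the speed of random walks*, Int. Math. Res. Not. (2008).

[Pi] G. Pisier, *Martingales with values in uniformly convex spaces*, Israel J. Math. 20 (1975).

[Ry] S.-Y. Ryoo, *Quantitative nonembeddability of groups of polynomial growth into uniformly convex spaces*, arXiv:2207.11305.

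[Sh] Y. Shalom, *Rigidity of commensurators and irreducible lattices*, Invent. Math. 141 (2000).

[Te] R. Tessera, *Asymptotic isoperimetry on groups and uniform embeddings into Banach spaces*, Comment. Math. Helv. 86 (2011).

[Wo] W. Woess, *Random walks on infinite graphs and groups*, Cambridge University Press, 2000.
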